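# Exceptional quotient singularities in all dimensions, and the sharp form of Thompson's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We complete the classification of exceptional quotient singularities. They exist precisely in dimensions 2, 3, 4, 5, 6 and 9, and in dimension 9 they come from exactly two collineation groups. We also prove that every finite subgroup of $\mathrm{GL}_n(\mathbb C)$ has a semi-invariant of degree at most $6n$. This bound is attained for every even $n$.

## 1. Introduction

Let $V=\mathbb C^n$, let $G\subset \mathrm{GL}(V)$ be finite, and let $\bar G$ be its image in $\mathrm{PGL}(V)$. Write $d(G)$ for the least positive degree of a semi-invariant of $G$. Write $\alpha(G)$ for Tian's invariant, that is, the $\bar G$-equivariant global log canonical threshold of $\mathbb P(V)$. Then $\alpha(G)\le d(G)/n$.

Call $G$ *exceptional* if $n\ge2$ and $(\mathbb P(V),D)$ is Kawamata log terminal (klt) for every $\bar G$-invariant effective $D\sim_{\mathbb Q}-K_{\mathbb P(V)}$. This holds if $\alpha(G)>1$. If $G$ has no reflections, it says exactly that $V/G$ is an exceptional singularity in Shokurov's sense [CS1]. Every quotient singularity comes from a group without reflections. The numbers $d(G)$, $\alpha(G)$ and exceptionality depend only on $\bar G$.

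**Previous results.** Exceptional groups with $n\le6$ were classified by Shokurov, Markushevich–Prokhorov [MP] and Cheltsov–Shramov [CS1, CS2]. There are none for $n=7$ [CS2]. One example was found for $n=9$ [CS3], and sporadic groups were treated in [CS4]. Cheltsov and Shramov conjectured in [CS1] that examples exist in arbitrarily large dimensions. In [CS3] they suggested the opposite, leaving $n=8$ and all $n\ge10$ open. Rubinstein's related question asks for which $n$ one can have $\alpha(G)>1$.

Thompson [Th] proved $d(G)\le4n^2$ and conjectured $d(G)\le Cn$. Tiep [Ti] proved this with $C=1184036$. In particular $\alpha(G)$ is bounded, as conjectured in [CS1, CS2].

**New results.** The normalizer of the Heisenberg group $3^{1+4}\subset\mathrm{GL}_9$ has image $\Gamma_1=3^4{:}\mathrm{Sp}_4(3)$ in $\mathrm{PGL}_9$. Let $\Gamma_0=3^4{:}(2^{1+4}.A_5)$ be its subgroup of index 27.

**Theorem A.** *For $n\ge7$ the following are equivalent:*

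1. *$G$ is exceptional;*
2. *$\alpha(G)>1$;*
3. *$n=9$ and $\bar G$ is conjugate to $\Gamma_0$ or $\Gamma_1$.*

*Hence exceptional quotient singularities of dimension $n$ exist if and only if $n\in\{2,3,4,5,6,9\}$.*

This disproves the conjecture of [CS1] and answers Rubinstein's question in every dimension. The group $\Gamma_1$ is the example of [CS3]. The example $\Gamma_0$ is new.

**Theorem B.** *Every finite $G\subset\mathrm{GL}_n(\mathbb C)$ has a semi-invariant of degree $6k$ for some $1\le k\le n$. Thus $d(G)\le6n$ and $\alpha(G)\le6$. The first bound is attained for every even $n$, and the second by the icosahedral group on $\mathbb P^1$.*

The proofs use the classification of finite simple groups, published character tables, and computations published in [CS2, CS3, CS4]. They need no new machine computation. The combination of a reduction to primitive groups with character estimates follows Tiep [Ti]. The use of minimal log canonical centres in §6 follows Cheltsov and Shramov. We use ATLAS notation, and logarithms are natural.

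## 2. Reduction to two propositions

By Aschbacher's theorem, in the form of [GT, Proposition 2.8], a finite $G$ is reducible, imprimitive, tensor decomposable, tensor induced, or of one of two types:

- **(E)** $n=p^k$, and up to scalars $G$ has an irreducible extraspecial normal subgroup $p^{1+2k}$, of exponent $p$ if $p$ is odd.
- **(S)** $G$ has an irreducible quasisimple normal subgroup $L$.

**Proposition 1.** *Let $n\ge7$. If $G$ has type (S), or has type (E) with $n\ne9$, then $d(G)\le n$.*

**Proposition 2.** *Let $n=9$, and let $G$ be primitive of type (E), neither tensor decomposable nor tensor induced. Then $G$ has a semi-invariant of degree 12. Either $d(G)\le6$, or $\bar G$ is conjugate to $\Gamma_0$ or $\Gamma_1$. Both of these groups have $\alpha>1$.*

*Proof of Theorem B.* We use induction on $n$. The case $n=1$ is trivial.

- If $G$ is reducible, pull back a semi-invariant from a quotient representation.
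- If $G$ permutes $m>1$ direct summands transitively, multiply the $m$ translates of a semi-invariant of the stabilizer of one summand.
- If $V=A\otimes B$, take semi-invariants $f_A,f_B$ of degrees $6k_A,6k_B$. Then $f_A^{k_B}\otimes f_B^{k_A}$ lies in $\mathrm{Sym}^dA^*\otimes\mathrm{Sym}^dB^*\subset\mathrm{Sym}^dV^*$ with $d=6k_Ak_B$.
- If $G$ permutes the factors of $V=W^{\otimes m}$ transitively, tensor together the translates of a semi-invariant of the stabilizer of one factor. The degree stays at most $6\dim W$.

Suppose none of these applies. For $n\ge7$ use the two propositions, raising a semi-invariant of degree at most $n$ to the sixth power. For $n=6$ there is a semi-invariant of degree at most 6 or of degree 12 [CS2, §3].

Let $n\le5$ and $G\subset\mathrm{SL}_n$. If $7\nmid|G|$, use Thompson's argument. Representations of $G$ in characteristics 0 and 7 correspond, and the degree $6n$ part of $\overline{\mathbb F}_7[x_1,\dots,x_n]/(x_i^7)$ is one-dimensional. If $7\mid|G|$, the lists of Blichfeldt and Brauer leave $L_2(7)$ with $n=3$, and $\mathrm{SL}_2(7)\subset2.A_7$ with $n=4$. These have invariants of degrees 4 and 8 respectively, and we take cubes.

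For sharpness, let $G=(\mu_{12m}\cdot\mathrm{SL}_2(5))\wr S_m\subset\mathrm{GL}_{2m}$. Each multihomogeneous component of a semi-invariant is $\mathrm{SL}_2(5)^m$-invariant, and its $m$ degrees are congruent modulo $12m$. Since $d(\mathrm{SL}_2(5))=12$, the total degree is at least $12m$. Finally, $\alpha(\mathrm{SL}_2(5))=6$ [CS2, §1]. ∎

*Proof of Theorem A.* Proposition 2 gives (3)⇒(2), and (2)⇒(1) is clear. Let $G$ be exceptional. Then $d(G)>n$, and $G$ is primitive [CS2, §1].

Suppose $G$ preserves $V=\mathbb C^a\otimes\mathbb C^b$ with $2\le a\le b$. Matrices of non-maximal rank form an invariant subvariety of codimension $c=b-a+1$. Average the divisor of a maximal minor over $G$ and multiply by $c$. The result has degree $ac<n$ and multiplicity at least $c$ along that subvariety. It is therefore not klt, a contradiction.

Suppose $V=W^{\otimes m}$ is tensor induced. For $m=2$ the determinant is a semi-invariant. For $(\dim W,m)=(2,3)$ so is Cayley's quartic hyperdeterminant. Otherwise $d(G)\le6\dim W\le n$ by the preceding proof. So this case is also impossible, and the two propositions give (3). ∎

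For $n=7$, Proposition 1 follows from [CS2, §5]. (An irreducible imprimitive group of prime degree $n$ is monomial, so it has $d(G)\le n$.) We assume $n\ge8$ from now on.

## 3. Two lemmas

Let $K\subset\mathrm{SL}(V)$ be finite and irreducible, with character $\chi$. Put $N=|\bar K|$, and let $N_2$ be the number of involutions in $\bar K$. By Molien's formula, the invariants of degree $n$ have dimension
$$\frac1N\sum_{g\in\bar K}\sigma(g),\qquad \sigma(g)=[t^n]\det(1-tg)^{-1}.$$
Here $\sigma(1)=\binom{2n-1}{n}\ge4^n/(4\sqrt n)$. If $K=[G,G]$ has such an invariant, then $G$ has a semi-invariant of degree $n$.

**Lemma 3.** *Suppose $|\chi(g)|\le c\le n$ for all non-scalar $g\in K$. Each of the following conditions gives an invariant of degree $n$.*

**(I)** *$c\ge4$ and*
$$N<B(n,c):=\frac{3^{n/2}}{4\sqrt n\,(2+3^{c/2}/c^2)}.$$

**(II)** *$c\ge1$ and $NM_3+N_2M_2<\binom{2n-1}n$, where*
$$M_m=[t^n]\,(1-t)^{-c}(1-t^m)^{-(n-c)/m}.$$

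**(III)** *$n\ge248$, $c=(1-\varepsilon)n$ with $\varepsilon\le1/3$, and*
$$\log N\le\tfrac12\varepsilon n\log3+\tfrac32\log n-\log10 .$$

*Proof.* For $|z|=1$, convexity of $-\log(5/4-x)$ gives $|1-z/2|^{-1}\le2\cdot3^{-(1-\mathrm{Re}\,z)/2}$. Cauchy's estimate on $|t|=1/2$ then gives
$$|\sigma(g)|\le4^n\,3^{-(n-|\chi(g)|)/2}.$$
For $0\le x\le c$ and $c\ge4$ we have $3^{x/2}\le2+x^23^{c/2}/c^2$. Since $\sum_{g\in\bar K}|\chi(g)|^2=N$, condition (I) implies $\sum_{g\neq1}|\sigma(g)|<\sigma(1)$. Condition (III) implies (I), because $c^2\ge4n^2/9$ and $3^{c/2}/c^2>200$.

For (II), write $\det(1-tg)^{-1}=\exp\sum_j\chi(g^j)t^j/j$. If $\bar g$ has order $m$, comparison of coefficients gives $|\sigma(g)|\le M_m$. The coefficients of $(1-t)^{-1}(1-t^m)^{-(n-c)/m}$ do not increase with $m$. Hence $M_m\le M_3$ for $m\ge3$. ∎

**Lemma 4.** *Let an elementary abelian group $A$ act projectively on $W$ with nondegenerate commutator pairing. If $g$ has finite order and normalizes this action, then*
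$$|\mathrm{tr}\,g|\le\dim W\cdot[A:C_A(g)]^{-1/2}.$$

*Proof.* Write $W=W_0\otimes W'$ with $W_0$ irreducible for $A$, and $g=g_0\otimes g'$ with unitary factors. The operators of $A$ form a basis of $\mathrm{End}\,W_0$. Conjugation by $g_0$ permutes this basis up to phases and has trace $|\mathrm{tr}\,g_0|^2$. Thus $|\mathrm{tr}\,g_0|^2\le|C_A(g)|$. ∎

## 4. Weil representations and type (E)

We will often use the following remark. In type (S), if the stabilizer of the character of $L$ in $\mathrm{Out}(L/Z(L))$ is cyclic, then an invariant of $L$ yields a semi-invariant of $G$ of the same degree.

### 4.1. Invariants from codes

Let $E_m$ be either a symplectic space of dimension $2m$ over $\mathbb F=\mathbb F_p$, with $p$ odd, or a Hermitian space of dimension $m$ over $\mathbb F=\mathbb F_{q^2}$. Its isometry group $I_m$ acts on the Weil representation $W_m=W_1^{\otimes m}$ [Ge]. In the unitary case we normalize the character to be $(-1)^m(-q)^{\dim\ker(g-1)}$.

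Give $\mathbb F^d$ the standard symmetric or Hermitian form, with $4\mid d$ or $2\mid d$ respectively. A *code* is a totally isotropic subspace $C$ of dimension $d/2$. The subgroup $C\otimes E_m$ of the Heisenberg group of $\mathbb F^d\otimes E_m$ fixes a unique line in $W_m^{\otimes d}$. This line is spanned by $\psi_C^{\otimes m}$ for some $\psi_C\in W_1^{\otimes d}$. Put $F_C(w)=\langle w^{\otimes d},\psi_C^{\otimes m}\rangle$. Then
$$F_C(w\otimes w')=F_C(w)F_C(w').\tag{1}$$

The next lemma goes back to Howe; compare [NRS].

**Lemma 5.** *The $F_C$ span the $I_m$-invariants of degree $d$ on $W_m$.*

*Proof.* Write $\mathbb F^d=Y\oplus Y^*$ with isotropic summands. In the Schrödinger model, $W_m^{\otimes d}$ is the permutation module of functions on $Y\otimes E_m$. A code is specified by its projection $Y_0\subset Y$ and a skew form $b$ on $Y_0$. Its vector is supported on $Y_0\otimes E_m$, where it equals $\psi(\langle b,\mathrm{Gram}(x)\rangle)$ for a fixed additive character $\psi$.

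Apply Fourier inversion in $b$ and Möbius inversion in $Y_0$. We obtain the characteristic functions of the sets of maps $x\colon Y^*\to E_m$ with given kernel and Gram matrix. By Witt's theorem these sets are the $I_m$-orbits. ∎

### 4.2. Weil representations of quasisimple groups

**Lemma 6.** *Let $G$ have type (S). Suppose $V$ is an irreducible Weil representation of $\mathrm{Sp}_{2m}(q)$ with $q$ odd, or of $\mathrm{SU}_m(q)$ or $\mathrm{SL}_m(q)$ with $m\ge3$. Then $d(G)\le n$.*

*Proof. Symplectic groups.* The stabilizer in the outer automorphism group is cyclic, and $\mathrm{Sp}_{2m}(p^f)\subset\mathrm{Sp}_{2mf}(p)$. So it suffices to find an invariant of $L$ when $q=p$. Then $V$ consists of the even or the odd functions on $\mathbb F_p^m$, and $\psi_C=1_C$. Since $F_C(\delta_0)=1$, the even part has a quartic invariant.

For the odd part, apply (1) and Lemma 5 to $w\otimes\delta_0\otimes\dots\otimes\delta_0$. It suffices to find an invariant of $\mathrm{SL}_2(p)$ on the odd part of $W_1$, of degree $d\le n$ with $4\mid d$.

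For $p=3,5,7,11,13$ there are invariants of degrees $3,12,4,3,4$ respectively. The first four are classical, and the last is in [CS2, §3]. Here $n\ge8$ forces $n\ge12$, so $d=12$ works. For $p=17$ we find an invariant of degree 8 by direct calculation in §5.2.

For $p\ge19$ take $d=4$. The codes are the lines of the two rulings of a quadric surface. The only linear relation among the $1_C$ is that the sums over the two rulings agree. Let $\eta$ be the product of signs on the group of signed permutations of four coordinates. We need $\sum_b\eta(b)1_{bC}\ne0$.

The elements preserving a ruling act on it through the octahedral group $S_4\subset\mathrm{PGL}_2(p)$, and $\eta$ becomes its sign character. The odd elements of $S_4$ have at most $6+12<p+1$ fixed points in total. So some $C$ has its stabilizer in $\ker\eta$. Our sum is then a nontrivial combination whose coefficients add up to zero on each ruling. Hence it is nonzero.

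*Unitary groups.* The space $W_1$ has an orthonormal basis of eigenvectors $e_\theta$, indexed by the nontrivial characters $\theta$ of $\mathrm{GU}_1=\mu_{q+1}$. Put $d=2k(q+1)$, with $k=1$ for $q\le5$ and $k=\lfloor(q-2)/2\rfloor$ otherwise. Then $d\le n$.

Take $\theta\ne\theta'$ and $v=e_\theta\otimes e_{\theta'}$. This vector lies in an irreducible $\mathrm{GU}_2$-module of dimension at least $q-1$. Let $T$ be the diagonal torus. The $q^2-q$ cosets $gT$ correspond to non-isotropic points. By Schur orthogonality, the numbers $x_g=|\langle gv,v\rangle|^2$ add up to at most $q$. The two coordinate points give $1$ and $0$. All other $T$-orbits have length $q+1$, so on them $x_g\le(q-1)/(q+1)$. Therefore
$$\Big|\sum_{gT\ne T}\langle gv,v\rangle^d\Big|\le(q-1)\Big(\frac{q-1}{q+1}\Big)^{d/2-1}\le(q+1)e^{-2k}<1 .$$
So the average of $v^{\otimes d}$ is nonzero. By Lemma 5, some code has $F_C(e_\theta)F_C(e_{\theta'})\ne0$.

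Now $V$ is the eigenspace in $W_m$ of a character $\tau$ of the centre. Write $\tau=\theta^{m-1}\theta'$ with $\theta,\theta'$ nontrivial, possibly equal. This is impossible only if $\tau=1$ and $q+1$ divides $m-1$. In that case write $\tau=(\theta^2)^{m-2}\theta\cdot\theta$ with $\theta$ a generator. Either way at most two distinct characters occur, so by (1) some $F_C$ is nonzero on $V$.

Up to scalars, $G$ lies in the group generated by the image of $\mathrm{GU}_m(q)$ and one operator normalizing it, which induces a field automorphism. So $G$ has a semi-invariant of degree $d$.

*Linear groups.* Here $V$ is attached to a character $\theta$ of $\mathbb F_q^*$. If $\theta^2=1$, then $V$ is real and has a unique invariant quadric. Otherwise $V$ is monomial for $\mathrm{GL}_m(q)$. The product of the coordinates is then a semi-invariant whose character is $\det_V^{-1}$ times a character of order at most 2. The field and graph automorphisms fixing $V$ preserve this character. They form a cyclic group, since the graph automorphism inverts $\theta$. So $G$ has a semi-invariant of degree $n$. ∎

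### 4.3. Proposition 1 in type (E)

For $p=2$, the complete weight enumerator of the Hamming code is an invariant of degree 8 of the full Clifford group [NRS].

For $p$ odd, $\bar G\subset\mathbb F_p^{2k}\rtimes\mathrm{Sp}_{2k}(p)$. Take a code of length $4p$ containing $(1,\dots,1)$. Then $F_C$ is also invariant under the Heisenberg group. This settles $k\ge2$ with $n\ne9$, and gives the semi-invariant of degree 12 in Proposition 2.

Let $n=p\ge11$. Consider $g=(v,s)\ne1$ in $\mathbb F_p^2\rtimes\mathrm{SL}_2(p)$. Let $A(t)=\prod(1-\zeta_p^jt)$, the product taken over the quadratic residues or over the non-residues. Up to rescaling $t$, the Weil representation gives:

| $s$ | $\det(1-tg)$ | $\lvert\sigma(g)\rvert$ |
|---|---|---|
| unipotent, possibly $1$ | $1-t^p$ or $(1-t)A(t)^2$ | $1$ |
| of order $2p$ | $(1-t)A(t^2)$ | $1$ |
| of order $m>1$, with $p-1=am$ | $(1-t)(1-t^m)^a$ | $\binom{2a}a$ |
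| of order $m>2$, with $p+1=am$ | $(1-t^m)^a/(1-t)$ | $0$ |

For the first two rows, use that $(1-t^p)/((1-t)A(t))$ is the complementary product. Hence
$$\sum_{g\ne1}|\sigma(g)|\le2p^4+p^2\binom{p-1}{(p-1)/2}+\frac{p^3(p+1)}2\sum_{am=p-1,\ m>2}\varphi(m)\binom{2a}a .$$
For $p=11$ this is $315326<352716=\sigma(1)$. For $p=13$ it is $3289078<5200300=\sigma(1)$. For $p\ge17$ it is at most $2p^4+p^22^{p-1}+p^54^{(p-4)/3}<4^p/(4\sqrt p)$. So there is an invariant of degree $p$. ∎

## 5. Proposition 1 in type (S)

Put $S=L/Z(L)$ and $K=[G,G]$, and use the notation of §3.

### 5.1. Cases with known invariants

If $V$ is orthogonal for $L$, its unique invariant quadric is a semi-invariant of $G$. Weil representations are covered by Lemma 6. If $S$ is sporadic, then $|\mathrm{Out}\,S|\le2$, and $L$ has an invariant of degree at most $n$ unless $(S,n)=(J_2,6)$; see [CS3, proof of Theorem 14] and [CS4].

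We also remove the following cases. In each, the stabilizer in $\mathrm{Out}\,S$ is cyclic [ATLAS].

- $(A_7,10)$, $(U_4(2),10)$, $(U_4(3),21)$. Here $V$ is the symmetric square of a projective representation of degree 4 or 6. Use the determinant.
- $(L_3(4),15)$, $(U_4(3),15)$. Here $V=\Lambda^2\mathbb C^6$. Use the Pfaffian.
- $(L_3(4),10)$, $(G_2(4),12)$. These are restrictions from $2.M_{22}$ and $6.\mathrm{Suz}$.
- $(\Omega_7(3),27)$ and its restriction $(G_2(3),27)$. For $3.\Omega_7(3)$, the module $\mathrm{Sym}^2V$ contains $V^*$ and $\Lambda^2V$ is irreducible. So there is a cubic invariant.
- Basic spin representations of $A_m$, $12\le m\le15$. Use the quartic and octic invariants of the half-spin representations of $\mathrm{Spin}_{12}$ and $\mathrm{Spin}_{14}$ [SK].
- $(A_{11},16)$. The image of the $\mathrm{Spin}_{10}$-equivariant quadratic map $V\to\mathbb C^{10}$ contains the isotropic cone. Pulling back $\sum x_i^3$ gives a nonzero sextic.

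All these cases are excluded in the rest of §5.

### 5.2. Degrees below 248

Hiss and Malle [HM] list all pairs $(L,V)$ in this range, with their indicators. The character values below are taken from [ATLAS], and from [Sr] for $\mathrm{Sp}_4(7)$. If $S=L_2(q)$ and $L$ is not an exceptional cover, then $q$ is odd, $n=q\pm1$, and $|\chi(g)|\le2$ for non-scalar $g$.

**Degree 8.** Consider $\mathrm{SL}_2(7)$, $\mathrm{SL}_2(9)$ and $4_1.L_3(4)$, together with $\mathrm{SL}_2(17)$, which was needed in Lemma 6. In each case $\bar K=S$. Elements of projective order $2,3,4,5,7,8,9,17$ have respectively
$$\sigma=35,\ 0,\ 3,\ 0,\ 2,\ -1,\ 0,\ \tfrac12(1\pm\sqrt{17}).$$
So the invariants of degree 8 have dimensions $44$, $23$, $2$ and $5$.

**Degrees 9 to 29.** The following table covers all remaining cases. Again $\bar K=S$. The set $\mathcal X$ consists of $A_7$, $A_8$, $L_3(3)$, $L_3(4)$, $U_3(3)$, $U_4(2)$, and $L_2(q)$ for $19\le q\le29$. The last column is a lower bound, evaluated at the smallest $n$ of the row. The columns from $c$ to $M_2$ are upper bounds, with $M_m$ evaluated at the largest $n$.

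| $n$ | $S$ | $c$ | $N$ | $N_2$ | $M_3$ | $M_2$ | $\binom{2n-1}n$ |
|---|---|---|---|---|---|---|---|
| 9 | $A_6$ | 1 | 360 | 45 | 17 | 70 | 24310 |
| 10 | $A_6,L_2(11)$ | 2 | 660 | 55 | 72 | 378 | 92378 |
| 12 | $A_6,L_2(11),L_2(13)$ | 2 | 1092 | 91 | 169 | 1386 | $1.3\cdot10^6$ |
| 14 | $A_7,L_2(13),Sz(8)$ | 2 | 29120 | 455 | 378 | 5148 | $2\cdot10^7$ |
| 15–18 | $A_6,A_7,L_3(3),L_2(17),L_2(19)$ | 3 | 5616 | 171 | 7590 | 166000 | $7.7\cdot10^7$ |
| 20 | $\mathcal X$ | 7 | 25920 | 435 | $1.6\cdot10^6$ | $1.5\cdot10^7$ | $6.8\cdot10^{10}$ |
| 21–22 | $\mathcal X$ | 7 | 25920 | 435 | $4.2\cdot10^6$ | $6\cdot10^7$ | $2.6\cdot10^{11}$ |
| 24–28 | $\mathcal X$ | 7 | 25920 | 435 | $7.2\cdot10^7$ | $3.7\cdot10^9$ | $1.6\cdot10^{13}$ |
| 21 | $A_9$ | 3 | 181440 | 1323 | 28743 | $1.3\cdot10^6$ | $2.6\cdot10^{11}$ |
| 26 | ${}^2F_4(2)'$ | 6 | $1.8\cdot10^7$ | 13455 | $9.3\cdot10^6$ | $4.2\cdot10^8$ | $2.4\cdot10^{14}$ |
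| 27 | ${}^2F_4(2)'$ | 6 | $1.8\cdot10^7$ | 13455 | $1.5\cdot10^7$ | $10^9$ | $9.7\cdot10^{14}$ |

Condition (II) holds in every row.

**Degrees 30 to 247.** The function $B(n,n/2)$ increases for $n\ge30$ and exceeds $(n+1)^3/2$. This settles $L_2(q)$ for all $n\ge30$. For $(U_4(3),36)$ we have $c=9$ and $N=3265920<B(36,9)$.

All other remaining characters satisfy $|\chi(g)|\le n/2$ on the non-scalar elements of $K$. So (I) applies, by the following comparison.

| $n$ | largest $\bar K$ | $N\le$ | $B(n,n/2)>$ |
|---|---|---|---|
| 30–44 | $U_4(2)$ | $25920$ | $34000$ |
| 45–51 | $U_4(3)$ | $3.3\cdot10^6$ | $4.3\cdot10^6$ |
| 52–77 | $U_5(2)$ | $1.4\cdot10^7$ | $3.7\cdot10^7$ |
| 78–247 | at most $U_6(2).3$ | $2.8\cdot10^{10}$ | $8.6\cdot10^{10}$ |

### 5.3. Small groups in large degree

From now on $n\ge248$. Suppose $S$ is $A_m$ with $m\le13$, or one of
$$L_3(4),\ U_4(3),\ U_6(2),\ \mathrm{Sp}_6(2),\ \mathrm{PSp}_6(3),\ \Omega_7(3),\ \Omega_8^+(2),\ \Omega_{10}^\pm(2),$$
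$$G_2(3),\ G_2(4),\ F_4(2),\ Sz(32),\ {}^2F_4(2)'.$$
Again [ATLAS] gives $c=n/2$. Condition (I) holds because $B(248,124)>10^{30}$. We exclude these groups below.

### 5.4. Alternating groups

Let $S=A_m$ with $m\ge14$. Every $g\ne1$ in $A_m$ has an $A_m$-conjugate $g'$ such that $g^{-1}g'$ is a double transposition:

- For a 3-cycle, work inside $A_4$.
- If $g$ has a cycle $(1\,2\dots l)$ with $l\ge6$, conjugate by $(14)(25)$.
- Otherwise the $S_m$-class of $g$ does not split. Conjugate by $(ab)$, where $a,b,ga,gb$ are distinct.

Lift $g,g'$ to conjugate unitary operators and put $\rho=|\chi(g)|/n$. Both make the Hilbert–Schmidt angle $\arccos\rho$ with the same scalar operator. Hence
$$2\rho^2-1\le\mathrm{Re}\,\chi(g^{-1}g')/n .$$

A spin character vanishes on lifts of double transpositions. So $\rho^2\le1/2$, and we may take $\varepsilon=0.29$. Also $n\ge2^{\lfloor m/2\rfloor-1}$.

Any other non-orthogonal character is a constituent of a self-conjugate character of $S_m$. The sum of all transpositions acts as zero in that representation of $S_m$. Let $r_3$ and $r_{22}$ be the values of $\chi/n$ on 3-cycles and double transpositions. Squaring the sum gives
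$$1+2(m-2)r_3+\tbinom{m-2}2r_{22}=0 .$$
Since $r_3\ge-1/2$, we get $r_{22}\le2/(m-2)$ and $\rho^2\le7/12$. So we may take $\varepsilon=0.23$. For $m\ge15$, also $n\ge m(m-1)(m-5)/12$ by [Ra].

In both cases (III) holds with $N=m!/2$. Use $n\ge248$ for $m\le18$, and the stated degree bounds for $m\ge19$.

### 5.5. Groups of Lie type

Let $S$ be defined over $\mathbb F_q$ in characteristic $p$, with untwisted rank $r$. All representations of the simple groups $\mathrm{Sp}_{2m}(2^f)$, ${}^3D_4(q)$, $P\Omega_8^\pm(q)$ and $\Omega_{12}^\pm(2)$ are orthogonal [Vi]. So $L$ is none of these.

If $G$ induced a triality automorphism, the cyclic centre of $L$ would be trivial, and that case is excluded. Hence $\bar K$ consists of inner-diagonal automorphisms. Also $p\nmid|Z(L)|$, except possibly for ${}^2E_6(2)$.

By [GS], every element of order $p$ in $S$ has $a$ conjugates generating $S$. For the groups in Lemma 7 we may take:

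- $a$ equal to the dimension of the natural module for classical groups, except that $a=5$ for $\mathrm{PSp}_4(q)$;
- $a=r+3$ for exceptional groups.

By irreducibility, each eigenspace of a non-scalar $p$-element of $L$ has codimension at least $\nu=n/a$.

**Lemma 7.** *Suppose $S$ is not a Suzuki or Ree group, $F_4(2^f)$ or $G_2(3^f)$. Put $\kappa=1/2$ if $S$ is symplectic with $q\ge5$, and $\kappa=1-1/p$ otherwise. Then $|\chi(g)|\le n-\kappa\nu$ for all non-scalar $g\in K$.*

*Proof. Case 1: the centralizer of $\bar g$ has order prime to $p$.* Then $\bar g$ is regular semisimple, so
$$|\chi(g)|^2\le|C_{\bar K}(\bar g)|\le(r+1)(q+1)^r.$$
This is at most $n^2/4$ by the degree bounds listed after the proof.

In the other cases $\bar g$ normalizes a proper parabolic subgroup, by the Borel–Tits theorem.

*Case 2: the $p'$-part $s$ of $g$ is non-scalar.* It acts nontrivially on the unipotent radical of that parabolic subgroup. Choose a minimal $g$-stable $p$-subgroup $U\subset L$ on which $s$ acts nontrivially. By minimality and coprime action, $U=[U,s]$, the Frattini subgroup $\Phi$ is central in $U$, and $g$ acts irreducibly and nontrivially on $U/\Phi$.

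A nontrivial $g$-stable irreducible character of $U$ is therefore nonlinear, with centre $\Phi$. By Lemma 4, the trace of $g$ on its isotypic component has modulus at most $1/p$ times the dimension. Components moved by $g$ contribute zero. Hence $n-|\chi(g)|\ge(1-1/p)\,\mathrm{codim}\,V^U\ge(1-1/p)\nu$.

*Case 3: $\bar g$ is unipotent.* Let $X$ be a long root subgroup, $Q$ the unipotent radical of its normalizer, and $P\supset Q$ a Sylow $p$-subgroup of that normalizer. We may assume $\bar g\in P$. For the groups considered, $P$ centralizes $X$, and the commutator is a nondegenerate $\mathbb F_q$-bilinear form on $Q/X$. Elements of $P\setminus Q$ act nontrivially on $Q/X$, and can act as transvections only if $S$ is symplectic.

If $S=U_3(q)$ and $g\in X$, then $-n/2\le\chi(g)\le\dim V^X$, since all nontrivial elements of $X$ are conjugate. In every other case we can conjugate $\bar g$ into $P\setminus X$.

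Suppose first that $p\nmid|Z(L)|$. On each nontrivial weight space of $X$, the group $Q/X$ acts projectively with nondegenerate pairing. The trace of $g$ there is zero if $g\in Q$. Otherwise Lemma 4 bounds it by $1/q$ times the dimension, or by $1/\sqrt q$ times the dimension if $S$ is symplectic. This suffices unless $S=\mathrm{PSp}_{2m}(3)$.

For $\mathrm{PSp}_{2m}(3)$, use the Siegel radical $A$, a self-centralizing elementary abelian normal subgroup of $P$. If $g\notin A$, then $g$ permutes the weight spaces of $A$, so $|\chi(g)|\le\dim V^{[A,g]}\le n-\nu$. If $g\in A$, it has order 3, so $|\chi(g)|^2\le n^2-3\nu(n-\nu)\le(n-\nu)^2$.

Finally let $S={}^2E_6(2)$ with $|Z(L)|$ even. The group $N_S(X)=Q{:}U_6(2)$ is perfect. It therefore preserves the two eigenspaces of a lift of the generator of $X$, each of dimension at least $\nu$. They give two different invariant commutator pairings on the irreducible module $Q/X$. One of them is nondegenerate, and we argue on its eigenspace as before. ∎

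We now apply (III) with $\varepsilon=\kappa/a$. For the groups omitted from Lemma 7, and for $\Omega_{14}^\pm(2)$, we have $\bar K=S$ and use instead Gluck's bound $\varepsilon=1/20$ [Gl].

Since $V$ is not a Weil representation, [TZ, Lü] give the following bounds.

| $S$ | $n\ge$ |
|---|---|
| $L_m(q),U_m(q)$, $m=3,4$ | $(q^m-q)/(q+1)$ |
| $L_m(q),U_m(q)$, $m\ge5$ | $(q^m-1)(q^{m-1}-q^2)/((q+1)(q^2-1))$ |
| $\mathrm{PSp}_{2m}(q)$ | $(q^m-1)(q^m-q)/(2q+2)$ |
| $P\Omega_m^{\epsilon}(q)$, $m\ge7$ | $q^{m-3}$ |
| $G_2(q)$ | $q^3-q$, and $q^4$ if $3\mid q$ |
| $Sz(q)$; ${}^2G_2(q)$; ${}^2F_4(q)$; $F_4(q)$ | $(q-1)\sqrt{q/2}$; $q^2-q$; $q^5$; $q^8$ |
| $E_6(q)$ and ${}^2E_6(q)$; $E_7(q)$; $E_8(q)$ | $q^9(q^2-1)$; $q^{16}$; $q^{28}$ |

We need three refinements. By [TZ], $n\ge780$ for $\Omega_9(3)$, and $n\ge248$ implies $n\ge588$ for $L_6(2)$. A double cover of $P\Omega_8^\pm(3)$ contains $2.\Omega_7(3)$ with the same centre, so there $n\ge520$ [ATLAS]. For these double covers, $N\le2|S|$ in plus type and $N=|S|$ in minus type.

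Substituting these bounds and $n\ge248$ verifies (III). In each family the degree bound grows as a power of $q$ and exponentially in $r$, whereas $\varepsilon^{-1}\log N=O(r^3\log q)$. The cases to check most closely are these.

| $S$ | $\varepsilon$ | $n\ge$ | $\log N<$ | right side of (III) $>$ |
|---|---|---|---|---|
| $L_4(4),U_4(4)$ | 1/8 | 248 | 20.8 | 22.9 |
| $L_5(2),U_5(2),\mathrm{PSp}_4(7)$ | 1/10 | 248 | 18.8 | 19.5 |
| $L_6(2)$ | 1/12 | 588 | 23.8 | 34 |
| $L_7(2),U_7(2)$ | 1/14 | 847 | 33.1 | 41 |
| $\mathrm{PSp}_4(9)$ | 1/10 | 288 | 21.3 | 22 |
| $\mathrm{PSp}_8(3)$ | 1/12 | 780 | 38.8 | 43 |
| $\Omega_9(3)$ | 2/27 | 780 | 38.8 | 39.4 |
| $P\Omega_8^\pm(3)$ | 1/12 | 520 | 30 | 30.8 |
| $\Omega_{14}^\pm(2)$ | 1/20 | 2048 | 62.8 | 65 |
| $G_2(8)$ | 1/10 | 504 | 29.2 | 34 |
| ${}^2G_2(27)$ | 1/20 | 702 | 23.1 | 26 |
| $E_6(2),{}^2E_6(2)$ | 1/18 | 1536 | 53.8 | 55 |

This proves Proposition 1. ∎

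## 6. Dimension nine

We prove the rest of Proposition 2. Up to scalars $G=E\rtimes H$, where $E=3^{1+4}$ and $H\subset\mathrm{Sp}_4(3)$.

For $H=\mathrm{Sp}_4(3)$, the dimensions of the constituents of $\mathrm{Sym}^kV^*$ are computed in [CS3]. They are $45$ for $k=2$; $5,160$ for $k=3$; and $45,180,270$ for $k=4$. The $E$-invariant parts for $k=6$ and $k=9$ decompose as
$$43=4+15+24,\qquad310=3\cdot5+3\cdot20+3\cdot30+40+45+60.\tag{2}$$

### 6.1. Reduction to $\Gamma_0$ and $\Gamma_1$

Let $U$ be the five-dimensional space of $E$-invariant cubics. The $\mathrm{PSp}_4(3)$-module $\mathrm{Sym}^2U$ is irreducible, so it embeds in the sextics.

The maximal subgroups of $\mathrm{Sp}_4(3)$ are two parabolic subgroups, $\mathrm{SL}_2(3)\wr S_2$, $2.S_6$, and $H_0=2^{1+4}.A_5$. The first three make $G$ imprimitive, tensor decomposable or tensor induced. The group $A_6$ has a unique invariant in $\mathrm{Sym}^2U$, so $H\subset2.S_6$ gives $d(G)\le6$.

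The group $H_0/\{\pm1\}=2^4{:}A_5$ acts irreducibly and monomially on $U$. A proper subgroup of it has an orbit of at most two coordinate lines, or is isomorphic to $A_5$, or normalizes $2^4{:}5$. In the first case, multiply the cubics in the orbit. In the other cases, use that $A_5$ and $2^4{:}5$ act by real representations, the latter irreducibly. Since $-1$ lies in the Frattini subgroup of $H_0$, every proper $H\subset H_0$ gives $d(G)\le6$.

It remains to prove $\alpha(G)>1$ for $H=H_0$. The same inequality for $\Gamma_1$ then follows.

### 6.2. Representations of $G=E\rtimes H_0$

**(a) $G$ has no semi-invariant of degree at most 9.** The group is perfect, so we look for invariants of degree 3, 6 or 9. The permutation character of $\mathrm{PSp}_4(3)$ on the cosets of $H_0/\{\pm1\}$ is $1+6+20$. So only the three 20-dimensional summands in (2) could contribute. The element $-1\in H_0$ has trace $[t^9](1-t)^{-5}(1+t)^{-4}=70$ on the 310-dimensional space, so its odd part has dimension 120. As $\mathrm{Sp}_4(3)$ has no faithful irreducible character of degree 5, 30, 40 or 45, all three summands are odd. They do not contribute.

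**(b) The constituents $45$, $5$ and $160$ remain irreducible.** For the first two, use the irreducibility on $H_0$ of the five-dimensional representations. For the third, $H_0$ contains $Q_8\wr S_2$, whose orbits on the 80 nontrivial characters of $E/Z(E)$ have lengths 16 and 64. It also contains an element of order 5, so it is transitive on these characters. The stabilizer of a character contains a $Q_8$ acting irreducibly on the two-dimensional weight space.

In particular $G$ is primitive, since $\mathrm{Sym}^2V$ is irreducible.

**(c) Every nonzero submodule of $\mathrm{Sym}^4V^*$ has dimension at least 45.** Write $\mathrm{Sym}^4V=V\otimes M$, and let $\mu$ be the character of $H_0$ on $M$. An irreducible character of $H_0$ of degree at most 4 is either trivial on $2^{1+4}$ or is the odd Weil character $\xi$. The first four rows below list $2^{1+4}$. The remaining rows list all other elements where $\xi\neq0$.

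| number of elements $s$ | $\det(1-ts)$ on $V$ | $\mu$ | $\xi$ |
|---|---|---|---|
| 1 | $(1-t)^9$ | 55 | 4 |
| 1 | $(1-t)^5(1+t)^4$ | 15 | −4 |
| 10 | $(1-t)^3(1+t)^6$ | −13 | 0 |
| 20 | $(1-t)(1-t^4)^2$ | 3 | 0 |
| 60 | $(1-t)^3(1+t^2)^3$ | 1 | 2 |
| 60 | $(1-t)(1+t)^2(1+t^2)^3$ | −3 | −2 |
| 80 | $(1-t)(1+t+t^2)^4$ | 4 | −2 |
| 80 | $(1-t)(1+t^2+t^4)^2$ | 0 | 2 |
| 384 | $(1-t^5)^2/(1-t)$ | 0 | −1 |
| 384 | $(1-t^{10})/(1+t)$ | 0 | 1 |

Thus $\mu$ sums to zero on $2^{1+4}$, and $\langle\mu,\xi\rangle=0$. This proves (c).

### 6.3. A minimal log canonical centre

Suppose $\alpha(G)\le1$, and fix a small $\epsilon>0$. By the tie-breaking lemma in [CS2, §2], there is an invariant log canonical pair $(\mathbb P^8,D)$ with $\deg D<9+\epsilon$ whose log canonical centres are the disjoint translates of one minimal centre. Let $Z$ be their union. Nadel vanishing gives
$$H^i(\mathcal I_Z(k))=0\qquad(i,k\ge1).$$
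Thus $H^0(\mathcal O_Z(1))=V^*$. By primitivity, $Z$ is irreducible, of dimension $e\ge1$. By (a), $e\le6$.

Let $\Lambda$ be the hyperplane class. By Kawamata's subadjunction, $Z$ is normal with rational singularities, and $K_Z\Lambda^{e-1}\le2\epsilon\deg Z$. Also $\deg Z\le126$ by the degree lemma in [CS2, §2]. So the integer $K_Z\Lambda^{e-1}$ is at most 0.

Put
$$q_k=h^0(\mathcal I_Z(k)),\quad\beta_i=h^i(\mathcal O_Z),\quad w_k=h^0(K_Z+k\Lambda).$$
Let $P$ be the Hilbert polynomial of $Z$, and put $x=P(0)=\sum(-1)^i\beta_i$. We have $\beta_e\le1$, because $K_Z\Lambda^{e-1}\le0$. For $k\ge1$, vanishing and duality give
$$P(k)=\tbinom{k+8}8-q_k,\qquad P(-k)=(-1)^ew_k.$$
We record four constraints.

**Divisibility.** By (b) and (c), $q_1=q_2=0$, $q_3\in\{0,5\}$, and either $q_4=0$ or $q_4\ge45$. If $3\nmid k$, the centre of $E$ acts nontrivially in degree $k$, so 9 divides $P(k)$ and $q_k$. Reducing the vanishing finite differences of $P$ modulo 9 gives:

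- $x\equiv165-q_3\pmod3$ always;
- $x\equiv165-q_3\pmod9$ if $e\le4$;
- $q_3=0$ if $e\le3$.

**The canonical degree.** Define
$$\sum h_kt^k=(1-t)^{e-8}-(1-t)^{e+1}\sum q_kt^k.$$
This is the numerator of the Hilbert series of the homogeneous coordinate ring $R$ of $Z$. It has degree at most $e+1$, with $h_{e+1}=(-1)^e(x-1)$. Riemann–Roch gives
$$\sum_k(2k-e-1)h_k=K_Z\Lambda^{e-1}\le0.\tag{3}$$

**The Buchsbaum inequalities.** The local cohomology of $R$ below the top is concentrated in degree zero. So $R$ is a Buchsbaum module over a linear Noether normalization [SV]. By Goto's theorem [Go], it is a direct sum of shifted syzygy modules of the residue field. Explicitly, it is the sum of a free module and $\beta_i$ copies of $\bigoplus_kH^0(\Omega^i_{\mathbb P^e}(k))$ for each $0<i<e$. Counting the free generators of degree $k$ gives
$$h_k\ge\tbinom{e+1}k(\beta_{k-1}-\beta_{k-2}+\dots\pm\beta_1)\qquad(2\le k\le e).\tag{4}$$

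**Multiplication.**
$$\text{If }w_3<80,\text{ then }w_4\ge9w_3.\tag{5}$$
Indeed, by the transitivity in (b), $E$ then acts trivially on $W=H^0(K_Z+3\Lambda)$. The kernel of $V^*\otimes W\to H^0(K_Z+4\Lambda)$ is $E$-stable, so it has the form $V^*\otimes W'$. Since $Z$ is integral, $W'=0$.

### 6.4. The contradiction

**Case $e\le3$.** Here $q_3=0$. For $e=1$ we get $h_3\ne0$, which is impossible. For $e=2$, the vector $h=(1,6,21,56)$ violates (3). For $e=3$ we have $h=(1,5,15,35,1-x)$. Then (3) gives $x\ge15$, while (4) gives $x\le9$.

**Case $e=4$.** Here $h=(1,4,10,20-q_3,35+5q_3-q_4,x-1)$. Inequalities (4) give $x\le4$ and $h_4\ge5(1-x)$. Inequality (3) reads
$$3h_4+5(x-1)\le7+q_3,$$
so $x\ge0$. The congruence modulo 9 forces $q_3=0$ and $x=3$. Then $36\le q_4\le45$, so $q_4=45$. Thus $h=(1,4,10,20,-10,2)$, which gives $(w_3,w_4)=(30,144)$. This contradicts (5).

**Case $e=5$.** Inequalities (4) give $\beta_1=\beta_2=0$ and $h_4=15+6q_3-q_4\ge15\beta_3$.

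If $q_3=5$, then $q_4\ge45$, so $h_4=\beta_3=0$. Thus $R$ has no module generators of degree 4 over the Noether normalization. Since the algebra $R$ is generated in degree one, it has none of higher degree either. So $h=(1,3,6,5)$ and $(w_3,w_4)=(5,36)$, contradicting (5).

If $q_3=0$, then $q_4=0$ and $\beta_3\le1$. Now (4) and (3) give
$$h_5=21-q_5\ge6(\beta_4-\beta_3),\qquad4h_5+6(\beta_3-\beta_4+\beta_5)\le0.$$
Hence $-6\le h_5\le0$. Since $9\mid q_5$, we get $h_5=-6$, $\beta_3=1$ and $\beta_4=0$. The congruence modulo 3 gives $x=0$. So $h=(1,3,6,10,15,-6,1)$ and $(w_3,w_4)=(30,171)$, again contradicting (5).

**Case $e=6$.** Applying (4) for $k=2,\dots,6$ gives in turn $\beta_1=\dots=\beta_4=0$, $q_3=q_4=q_5=0$, and $7\ge h_6\ge7\beta_5$. Since 3 divides $x=1-\beta_5+\beta_6$, we get $\beta_5=1$ and $\beta_6=0$. Then $h=(1,2,3,4,5,6,7,-1)$, and the sum in (3) equals 21, a contradiction.

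Hence $\alpha(G)>1$. This completes the proof of Proposition 2, and with it the proofs of Theorems A and B. ∎
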